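# Non-vanishing of genus zero Hurwitz numbers

Claude

*Autonomous unpublished manuscript*

**Abstract** The *Hurwitz existence problem* asks which ramification profiles occur for branched covers of $\mathbb P^1$. It is also the local obstruction to lifting a *tropical cover*. We prove a local-global principle for it in genus zero, in arbitrary degree and with any number of branch points. Under one inequality on the sizes of the ramification indices, a collection of profiles belongs to an indecomposable rational function if and only if it passes a test in finitely many finite subgroups of $SU(2)$. The function can then be chosen with alternating or symmetric monodromy. The proof glues small covers to inseparable maps in characteristic $p$.

## 1 Introduction

Hurwitz numbers count covers of $\mathbb P^1$ with prescribed ramification. Cavalieri, Johnson and Markwig [5] computed double Hurwitz numbers as weighted sums over tropical covers. Their vertices record simple ramification, and all their weights are visibly positive. Once arbitrary ramification is allowed at the vertices, the weights involve local Hurwitz numbers [3], and a tropical cover lifts to an algebraic one exactly when none of these vanishes [1].

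Deciding whether a Hurwitz number vanishes is a problem that goes back to Hurwitz [14]; see [18] for a survey. The Riemann–Hurwitz formula is necessary, but Edmonds, Kulkarni and Stong [6] showed that it is insufficient in every composite degree, already in genus zero. The answer is known when one profile has at most two parts [2, 6, 15], and for three profiles one of which is a single cycle [4, 23]. Song, Wen and Zhang [19] recently proved that there is no obstruction in prime degree.

In composite degree there are many obstructions. Pascali and Petronio [17] and Pakovich [16] traced large families of them to spherical orbifolds: a finite rotation group can forbid a rational function, or force it to be a composition. To our knowledge, no general converse has appeared in the literature.

The purpose of this paper is to prove such a converse. Consider genus zero profiles of degree $d$. Let $M$ be the largest ramification index, and let $A\ge2$ bound the average index in each profile. Let $\Delta$ be the number of indices that differ from the nearest of the Euclidean patterns $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. Our main theorem (Theorem 6.1) gives an absolute constant $C$ such that, whenever

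$$\Delta\ge A^C M,$$

*the profiles belong to an indecomposable rational function if and only if no finite subgroup of $SU(2)$ obstructs this.* When $\Delta$ is comparable to $d$, the inequality allows arbitrary indices up to a fixed power of $d$. It allows indices up to a constant fraction of $d$ if the averages are bounded. There is no assumption on the arithmetic of $d$ or on common divisors of the indices.

The theorem does not settle the whole existence problem. It leaves out profiles very close to a Euclidean pattern, where the statement can fail (Example 6.3). It also leaves out profiles with very few parts or with a very large part, and covers of positive genus. We have not computed $C$.

The proof has two ingredients. The first is a small cover, the *core*, which contains all indices with unusual divisibility properties, at the price of one unwanted branch point. The second is a gluing theorem, which removes an unwanted branch point while adding a large prescribed collection of indices. It deforms the composition of the Frobenius map with the quotient map of a finite rotation group.

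The picture of an inseparable component surrounded by tails comes from Wewers [21]. Its use for the existence problem, with tails supplied by a lemma of Henrio [13], is due to [19]. Our gluing theorem adds the rotation group and allows arbitrary smaller covers to be attached. We prove it by a direct dimension count.

Section 2 fixes notation and Sect. 3 defines the obstructions. Section 4 proves the gluing theorem. Section 5 builds the small covers, and Sect. 6 states and proves the main theorem.

## 2 Hurwitz numbers

A *cover* always means a branched cover of the sphere by the sphere.

**Definition 2.1** A *datum* of degree $d$ is a tuple $\Lambda=(\lambda_1,\dots,\lambda_n)$ of partitions of $d$, with $n\geq 3$, which has $(n-2)d+2$ parts in total. The parts of $\lambda_j$ have *color* $j$. The *mass* of a collection of parts $e$ is $\sum e$, and its *ramification* is $\sum(e-1)$. The *Hurwitz number* $H^0_d(\Lambda)$ is the weighted number of covers with profile $\lambda_j$ over a fixed point $t_j$, for $j=1,\dots,n$.

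**Definition 2.2** A *signature* is a tuple $s=(s_1,\dots,s_n)$ of positive integers. Put $\chi(s)=2-\sum(1-1/s_j)$. We call $s$ *Euclidean* if $\chi(s)=0$. We call it *spherical* if its entries greater than $1$ form one of the lists
$$\emptyset,\quad (c,c),\quad (2,2,c),\quad (2,3,3),\quad (2,3,4),\quad (2,3,5).$$
We let $\Delta=\Delta(\Lambda)$ be the minimum, over Euclidean $s$, of the number of parts that differ from the entry of $s$ of their color.

A datum has fewer than $2d$ parts greater than $1$, so $\Delta\le 6d$. For every signature,

$$\sum_j\sum_{e\in\lambda_j}\Big(\frac e{s_j}-1\Big)=\chi(s)\,d-2. \tag{1}$$

We use the following known facts.

- **(F1)** A datum containing the partition $(d)$ is realized by a cover (Thom; see [6, Proposition 5.2]).
- **(F2)** Let $\mu,\nu$ be partitions of $r$ with $N\le r+1$ parts in total, and suppose the gcd of all these parts is $1$. Then $(\mu,\nu,(N-1,1,\dots,1))$ is realized by a cover [4, 23].
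- **(F3)** Let $\mathcal O$ be a complete discrete valuation ring with residue field $\overline{\mathbb F}_p$, and fix branch points with distinct reductions. Every type of cover whose monodromy group has order prime to $p$ occurs over $\mathcal O$. All such covers have good reduction, with the same monodromy. A tame cover in characteristic $p$ lifts to characteristic zero with the same profiles and monodromy group [11].

We also use two operations. *Splitting* a branch point replaces its monodromy by a product of permutations with the same total ramification. This can only enlarge the monodromy group. *Slit gluing* cuts two covers along embedded lifts of the same arc and reglues them crosswise. The local degrees at corresponding endpoints add, and all other parts are kept.

## 3 Spherical obstructions

Let $s$ be spherical. There is a Galois cover $\theta:\Sigma\to\mathbb P^1$ with local degree $s_j$ over $t_j$, where $\Sigma$ is the round sphere. Its group $G\subset SO(3)$ has order $m=2/\chi(s)$. We call the points of $\theta^{-1}(t_j)$ the *sites* of color $j$. There are $V=(n-2)m+2$ sites.

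**Definition 3.1** An *entry* consists of a part $e$ and a site $z$ of the same color $j$. Its *angle* is $\alpha=e/s_j$, and its *rotation* is the rotation by $2\pi\alpha$ about $z$. Lift to $SU(2)$, starting at $1$, the path of rotations about $z$ from angle $0$ to angle $2\pi(\alpha-1)$. The endpoint is the *spinor* of the entry.

A *marking* is a sequence of entries whose spinors have product $(-1)^\nu$, with $\nu\in\{0,1\}$. The datum $\Lambda$ is *$s$-admissible* if some marking uses each part exactly once, has $\nu=0$, and has rotations that generate $G$.

This is a finite condition in the preimage of $G$ in $SU(2)$. The sign is the usual lifting obstruction for projective structures, as in [9].

For a cover $f$, analytic continuation of $\theta^{-1}\circ f$ defines a *holonomy group* $H\subset G$. It is the smallest subgroup for which $f$ factors through $\Sigma/H\to\Sigma/G$. We call $f$ *full* if $H=G$. Equivalently, $f$ and $\theta$ have no common left factor of degree greater than $1$, or their fiber product is irreducible. Fullness is preserved by splitting and by the reduction in (F3).

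**Lemma 3.2** *Every standard system of loops around the points of $f^{-1}\{t_1,\dots,t_n\}$ gives a marking of the datum of $f$ with $\nu=0$, whose rotations generate $H$. In particular, the datum of an indecomposable cover of degree greater than $m$ is $s$-admissible.*

*Proof* Choose a coordinate $x$ on the source with $\infty$ at a general point. The direction of $(\theta^{-1}\circ f)_*\partial_x$ is an equivariant multivalued map to the unit tangent bundle of $\Sigma$, which is $SO(3)$. Lifting this map to $SU(2)$ lifts the holonomy representation.

Near a part of angle $\alpha$, the map $\theta^{-1}\circ f$ has the form $x^\alpha$, centered at a site. Its derivative turns by $2\pi(\alpha-1)$, so the loop maps to the spinor. Around $\infty$ the derivative makes two full turns, so that loop maps to $1$. □

The *formal degree* of a marking is

$$\frac m2\Big(2+\nu+\sum(\alpha-1)\Big)\in\mathbb Q/m\mathbb Z. \tag{2}$$

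By (1), a marking of a whole datum with $\nu=0$ has formal degree $d$. The following moves preserve the formal degree:

(i) inserting or deleting an entry with integral angle;

(ii) exchanging two neighboring entries by a braid move, which conjugates one of them by the other;

(iii) deleting $2m$ consecutive entries which are *alike*, meaning that they have the same site and the same angle modulo $2$.

*Example 3.3* For $s=(c,c,1,\dots,1)$, admissibility says that no prime factor of $c$ divides all parts of $\lambda_1$ and $\lambda_2$. For $s=(2,3,5)$, suppose every part of color $j$ is divisible by $s_j$. Then all rotations are trivial, so any realization factors through $\theta$. The sign condition says that $60$ divides $d$. Both obstructions appear in [16].

## 4 Gluing to the Frobenius map

In this section $s$ is spherical, $p$ is an odd prime and $\Bbbk=\overline{\mathbb F}_p$.

### 4.1 Two lemmas in characteristic $p$

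The first lemma is essentially a case of [13, Proposition 3.16].

**Lemma 4.1** *Let $1\le h<p$. Let $e_0,\dots,e_h$ be integers whose sum is divisible by $p$, while no nonempty proper subsum is. Write*
$$\prod_{i=1}^h(1-\beta_iX)^{e_i}=1+\sum_{l\ge1} E_l(\beta)X^l.$$
*For each $u\in\Bbbk^*$ there is a point $\beta$, with $0,\beta_1,\dots,\beta_h$ distinct, at which the map $(E_1,\dots,E_h)$ is étale and takes the value $(0,\dots,0,u)$.*

*Proof* Put $\beta_0=0$ and $\pi_l=\sum e_i\beta_i^l$. The $h-1$ homogeneous equations $\pi_1=\dots=\pi_{h-1}=0$ have a nonzero solution, and $\pi_0=0$.

If the $\beta_i$ took at most $h$ values, the Vandermonde determinant would force the $e_i$ at each value to sum to zero. This is excluded, so the $\beta_i$ are distinct. The same determinant then shows that $\pi_h\ne0$ and that $(\pi_1,\dots,\pi_h)$ is étale at $\beta$. Apply Newton's identities and rescale $\beta$. □

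**Lemma 4.2** *Let $Z\subset\Bbbk$ have $V$ elements. Let $\Omega=\prod_{z\in Z}(x-z)^{v_z}$, where $0\le v_z<p$ and $\sum v_z=2p+q-1$. Suppose that $2V^2<q<p/(2V)$ and that $v_z\ge q$ for at least three $z$. Then the set of $y\in\Bbbk\setminus Z$ for which $\Omega\,(x-y)^{-q-1}dx$ has residue zero at $y$ is finite, and it has more than $V$ elements.*

*Proof* Call $z$ big if $v_z\ge q$. A Möbius change of coordinate multiplies the form by a $p$-th power. This does not affect the vanishing of the residue, since the pole has order at most $p$. So we may move a big point to $\infty$.

The condition then says that $y$ is a root of the derivative $\Phi=\Omega^{(q)}$. This polynomial has degree exactly $2p-1-v_\infty$, and it vanishes to order exactly $v_z-q$ at each finite big point. If there are $b\ge3$ big points, the number of its other roots, with multiplicity, is
$$(b-2)q+\sum_{v_z<q}v_z.$$
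This lies between $q$ and $Vq$.

Let $y$ be one of these roots, let $v<q$ be the order of $\Omega$ at $y$, and write $\Omega=\sum c_i(x-y)^i$. Clearing denominators in $\Omega'/\Omega$ expresses $(i-v)c_i$ linearly in $c_{i-1},\dots,c_{i-V+1}$. If $y$ had multiplicity at least $V$, we would get $c_i=0$ for all $q\le i<p$. The multiplicity would then be at least $p-q>Vq$, which is impossible.

There are therefore more than $2V$ distinct roots, and at most $V$ of them have to be discarded. □

### 4.2 Blocks

**Definition 4.3** A *block* assigns to each site $z$ of color $j$ a *cluster* of $n_z$ integers of absolute value less than $p$, where $2\le n_z\le p$. The cluster must have sum $s_jp$, and no nonempty proper subsum may be divisible by $p$. The *order* $q$ of the block is defined by

$$\sum_z(p-n_z)=2p+q-1. \tag{3}$$

We require that $2V^2<q<p/(2V)$, and that $p-n_z\ge q$ for at least three sites.

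**Theorem 4.4** *Suppose we are given a block of order $q$ and the following covers, of total degree $r<p$:*

- *a full cover $\varphi$, whose branch points may include $t_1,\dots,t_n$ and further points, with profile $(q,1,\dots,1)$ over one further point $t_0$;*
- *for each negative member $-e$ of a cluster of color $j$, a cover branched only over $t_1,\dots,t_n$, with a distinguished part $e$ of color $j$. We call these covers plugs.*

*Then there is an indecomposable cover of degree $mp+r$ whose monodromy group has order divisible by $p$. Its parts over $t_1,\dots,t_n$ are the positive members of the clusters, the parts of $\varphi$, and the undistinguished parts of the plugs. It is unramified over $t_0$. Over all other points it has the same parts greater than $1$ as $\varphi$.*

*Proof* We first construct a function with a pole at each place where a cover is to be attached.

**Step 1: the equations.** Let $W$ be the ring of Witt vectors of $\Bbbk$. Choose a model $g=S/T$ of $\theta$ over $W$ with good reduction and branch points $c_j\in W$, where $S$ is monic of degree $m$ and $\deg T=m-1$. Put $t_j=c_j^p$ and
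$$G_j=S-c_jT=\prod_{z\text{ of color }j}(x-z)^{s_j},\qquad S^p-t_jT^p=G_j^p-pC_j.$$

Write $h_z=n_z-1$. Let $\tau$ be a variable, and let $\varepsilon,\sigma,\delta_z$ be positive powers of $\tau$ with $\sigma^p=\delta_z^{h_z}=\varepsilon$. Let $\kappa$ be the sum of the distinguished parts. Introduce the unknowns

- $y$ and $\eta$;
- $w_z$ for each site, three of which are set to $0$;
- $u_{z,l}$ for $1\le l\le h_z$, with one $u_{z,h_z}$ set to $1$;
- the coefficients of polynomials $P_1,Q_1$ with $\deg P_1<mp+q+\kappa$ and $\deg Q_1\le mp$.

By (3) there are $nmp+\kappa$ unknowns. Let $\mathcal A$ be the completion of $W[\tau,\text{unknowns}]/(p-\varepsilon\eta)$ at a closed point where $\tau=0$ and all $u_{z,h_z}\ne0$. The point is chosen in Step 2. The ring $\mathcal A$ is regular of dimension $nmp+\kappa+1$.

Let $e_0,\dots,e_{h_z}$ be the cluster at $z$. By Lemma 4.1 we can solve $E_l(\beta)=\delta_z^{h_z-l}u_{z,l}$ in $\mathcal A$, for $1\le l\le h_z$. Put $x_{z,i}=z+\sigma w_z+\delta_z\beta_i$, with $\beta_0=0$. As Laurent series in $1/x$,

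$$\prod_i(x-x_{z,i})^{e_i}\equiv(x-z)^{s_jp}(1+\varepsilon U_z)\pmod{\varepsilon\tau},\qquad U_z=-\frac{s_jw_z^p}{(x-z)^p}+\sum_{l=1}^{h_z}\frac{u_{z,l}}{(x-z)^l}. \tag{4}$$

Let $F_j$ and $D_j$ be the products of the factors $(x-x_{z,i})^{|e_i|}$ over the positive and the negative members of color $j$, respectively. By (4),
$$F_j=D_jG_j^p+\varepsilon H_j,\qquad H_j\equiv D_jG_j^p\sum_{z\text{ of color }j} U_z\pmod\tau .$$
Put
$$D=(x-y)^q\prod_j D_j,\qquad P=DS^p+\varepsilon P_1,\qquad Q=T^p+\varepsilon Q_1,\qquad f=\frac{P}{DQ}.$$
Modulo $F_j$, the polynomial $P-t_jDQ$ is $\varepsilon$ times the left side of

$$P_1-t_jDQ_1-\eta DC_j-(D/D_j)H_j\equiv0\pmod{F_j}. \tag{5}$$

We impose (5) for every $j$. These are $\sum\deg F_j=nmp+\kappa$ equations.

**Step 2: the solutions with $\tau=0$.** We work over $\Bbbk$, with $y$ neither a site nor a pole of $g$. Put
$$\psi=\frac{P_1T^p-DS^pQ_1}{DT^{2p}}.$$
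Since $T^p$ and $DS^p$ are coprime, the pairs $(P_1,Q_1)$ correspond bijectively to the functions $\psi$ whose poles are bounded by $2p\,g^{-1}(\infty)$ plus the zeros of $D$. The equations (5) say that at each site $z$ of color $j$,

$$\psi-\eta\,C_j/T^p\equiv(g-c_j)^pU_z\pmod{(x-z)^{s_jp}}. \tag{6}$$

The definition of $C_j$ gives $d(C_j/T^p)=(g-c_j)^{p-1}dg-g^{p-1}dg$. So (6) forces the form
$$\omega=d\psi+\eta\,g^{p-1}dg$$
to vanish at $z$ to order at least $s_jp-n_z$, with equality exactly when $u_{z,h_z}\neq 0$. The poles of $\omega$ have order at most $2p$ at the poles of $g$, and at most $q+1$ at $y$. By (3), these conditions determine $\omega$ up to a scalar:
$$\omega=c\,(g')^p\,\Omega\,(x-y)^{-q-1}dx,\qquad \Omega=\prod_z(x-z)^{p-n_z}.$$
The normalization of one $u_{z,h_z}$ determines $c\ne0$ in terms of $y$.

The Cartier operator shows that $g^{p-1}dg-(g')^px^{p-1}dx$ is exact. Hence $\omega-\eta g^{p-1}dg$ is exact if and only if
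$$\big(c\,\Omega\,(x-y)^{-q-1}-\eta x^{p-1}\big)dx$$
is exact. The polynomial part of this function has degree $2p-2$. So exactness means that the residue at $y$ vanishes and that $\eta$ has one particular value. By Lemma 4.2 there are finitely many such $y$. At least one is not a pole of $g$, because $m<V$.

Fix such a $y$. Partial fractions give a primitive $\psi$ with the allowed poles, regular at the sites. It is unique up to adding $\xi^p$, where $\xi$ has poles bounded by $2g^{-1}(\infty)$. These $\xi$ form a space of dimension $2m+1$.

Consider the principal part of $(\psi-\eta C_j/T^p)/(g-c_j)^p$ at $z$. Its terms have pole orders among $1,\dots,h_z$ and $p,2p,\dots,s_jp$, and the term of order $h_z$ is nonzero. To satisfy (6) we must cancel the terms of orders $2p,\dots,s_jp$ at every site, and the term of order $p$ at three sites. This prescribes jets of $\xi$ of total length $(2m-2)+3$, so there is exactly one such $\xi$. Then (6) determines all $w_z$ and $u_{z,l}$.

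Thus (5) has an isolated solution on $\tau=0$, and there all $u_{z,h_z}\ne0$. We complete at this point. By Krull's theorem the quotient of $\mathcal A$ by (5) has dimension at least one, while its quotient by $\tau$ has dimension zero. So (5) has a solution in a complete discrete valuation ring $\mathcal O$ with residue field $\Bbbk$, in which $0<|\tau|<1$. Its fraction field may have characteristic $0$ or $p$. We work over a completed algebraic closure of that field.

**Step 3: attaching the covers.** The function $f$ reduces to $g^p$. The quotient $(P-t_jDQ)/F_j$ reduces to $D/D_j$. Hence on the residue disc of a site $z$ of color $j$,
$$f-t_j=\text{unit}\cdot\prod_i(x-x_{z,i})^{e_i}.$$
So the positive members occur as local degrees over $t_j$. For a negative member $-e$, the disc $|x-x_{z,i}|<|\delta_z|$ maps onto $\{|t-t_j|>|\delta_z|^{s_jp}\}$ as an $e$-th power map, ramified over $\infty$.

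Put $t_0=g(y)^p$. Since $\psi$ has a pole of order exactly $q$ at $y$, the value $P_1(y)$ is a unit. On the disc $|x-y|<|\varepsilon|^{1/(q+1)}$ we therefore have
$$f-t_0=\varepsilon\cdot\text{unit}\cdot(x-y)^{-q}.$$
This disc maps onto $\{|t-t_0|>|\varepsilon|^{1/(q+1)}\}$ as a $q$-th power map.

By (F3), realize $\varphi$ and the plugs over $\mathcal O$ with good reduction. Each has a special point, over $t_0$ or over some $t_j$; call that value $t_*$. The residue disc of the special point maps onto $\{|t-t_*|<1\}$ as a power map.

Thus the cover and the corresponding disc of $f$ give the same Kummer cover of an annulus $\{\varrho<|t-t_*|<1\}$. Remove from the disc of $f$ the part lying over $|t-t_*|\ge1$. Remove from the special residue disc the part lying over $|t-t_*|\le\varrho$. Glue along the annuli.

Each gluing replaces a disc by a disc. So the result is a smooth proper analytic curve of genus zero with a finite map to $\mathbb P^1$, that is, a rational function $\tilde f$.

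Counting poles gives $\deg\tilde f\le mp+r$. The parts listed in the theorem occur, and they have mass $mp+r$ in each color, so equality holds. By (3), the listed parts have total ramification $2(mp+r)-2$. All of them are less than $p$. So $\tilde f$ is separable and tame, with no other ramification.

**Step 4: monodromy.** Consider the preimages of the Gauss point in the Berkovich line. One is a point $\zeta$ with reduction $g^p$. There is one more for each attached cover, and these have total degree $r<p$. In particular $\tilde f$ has bad reduction, so $p$ divides the order of its monodromy group.

Suppose $\tilde f=f_1\circ f_2$. The local degrees of $f_2$ at $\zeta$ and of $f_1$ at $f_2(\zeta)$ have product $mp$.

Assume first that $p$ divides the local degree of $f_1$. Then $\zeta$ is the only preimage of $f_2(\zeta)$, so $f_2$ has good reduction $\bar f_2$, of degree dividing $m$. The local degree of $\bar f_2$ at $\bar y$ divides $p$, so it is $1$. Every residue disc in the fiber of $\bar f_2$ through $\bar y$ contains a preimage of the Gauss point. Among the residue discs over $\bar t_0$, only that of $\bar y$ does. Hence $\deg f_2=1$.

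Assume next that $p$ divides the local degree of $f_2$. Then $\deg f_2>r$, so $f_2(\zeta)$ is the only preimage of the Gauss point under $f_1$. Thus $f_1$ has good reduction $\bar f_1$, of degree dividing $m$. Write $g^p=\bar\theta(x^p)$, where $\bar\theta$ is the Galois cover of signature $s$ branched at the $\bar t_j$. Since $\bar f_1$ is separable, it is a left factor of $\bar\theta$. It is also a left factor of the reduction of $\varphi$. Fullness gives $\deg f_1=1$.

So $\tilde f$ is indecomposable. If the characteristic is $p$, we lift $\tilde f$ by (F3). □

## 5 Cores and plugs

In this section $\Lambda$ is a datum with $n\le16$ and largest part $M$. Each partition has at least $d/A$ parts, where $A\ge2$. We assume that $\Delta\ge A^CM$ for a large absolute constant $C$, and that $\Lambda$ is admissible for all spherical signatures with entries at most $2A$.

*All constants implied by $O(\cdot)$ are at most $A^c$, with $c$ absolute and independent of $C$.* Put $L=\Delta/A^{C/2}$. Quantities that are $O(M)$ are then much smaller than $L$, and quantities that are $O(L)$ are much smaller than $\Delta$.

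### 5.1 The background

Each color has at least $d/(2A)$ parts of size at most $2A$. So there is a least size $a_j\le2A$ that occurs at least $\Delta/(10^4A^2)$ times in $\lambda_j$. We call the parts of color $j$ and size $a_j$ *background parts*. We call a color *heavy* if its ramification is at least $d/(16A)$.

**Lemma 5.1** *We have $\chi(a)>0$, and at least three colors are heavy. If some $a_j\ge7$, then $\Delta\ge d/(2A)$.*

*Proof* At most $\Delta/600$ parts are smaller than the background of their color. By (1), $\chi(a)\ge-1/100$. Negative values of $\chi$ are at most $-1/42$, so $\chi(a)\ge0$. If $\chi(a)=0$, then all $a_j\le6$, and (1) shows that at most $\Delta/100$ parts exceed the background. This contradicts the definition of $\Delta$.

Each color has ramification at most $d-d/A$, and the total is $2d-2$. This gives three heavy colors.

If $\Delta<d/(2A)$, each entry of the nearest Euclidean signature occurs more than $\Delta$ times in its color. So all $a_j\le6$. □

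There are two cases. If $a$ has three entries greater than $1$, we call it *triangular*. It is then spherical, and its group $\Gamma$ has order at most $A^6$. Otherwise we call $a$ *cyclic*. We then number the colors so that $a=(a_1,a_2,1,\dots,1)$ with $a_1\le a_2$, and so that $j\in\{1,2\}$ is heavy whenever $a_j=1$.

**Definition 5.2** A nonzero residue class modulo $a_j$ is *abundant* if it contains at least $A^{20}$ parts of color $j$. In each abundant class we select half of these parts, congruent to each other modulo $2a_j$, and call them *witnesses*. Let $b_j$ be the gcd of $a_j$ and the abundant classes. A part of color $j$ is *rare* if $b_j$ does not divide it.

There are $O(1)$ rare parts. Every multiple of $b_j$ is congruent modulo $a_j$ to a sum of at most $a_j$ witnesses. The constructions below together use fewer than $A^{16}$ witnesses from each class, so witnesses never run out.

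We now choose the signature $s$ to which Theorem 4.4 will be applied. If $b$ is spherical, put $s=b$ and $k=1$. Otherwise $b$ equals $1$ outside two colors $i,i'$. We take these among the three colors with $a_j>1$ in the triangular case, and we take $\{i,i'\}=\{1,2\}$ in the cyclic case. We then put
$$s_i=s_{i'}=m=\gcd(b_i,b_{i'}),\qquad s_j=1\text{ otherwise},\qquad k=b_ib_{i'}/m^2>1.$$
In both cases $m$ is the order of the group of $s$. Since $s_j\mid a_j$, a cover which is full for a triangular $a$ is full for $s$.

### 5.2 Polygons

The next construction glues triangles and lunes, as in Gupta's work on projective structures [12].

**Lemma 5.3** *Let $a$ be triangular. Take $l$ entries for $a$ with non-integral angles $\alpha_i$ and rotations $g_i$. Let $w$ be a site of color $j$, and put $w_i=g_{i+1}\cdots g_lw$. Suppose that $w_0=w$, that $w_{i-1}\ne w_i$ for all $i$, and that either $l=2$ or the $w_i$ take at least three values.*

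*Then there is a cover of degree $O(lM)$ whose parts are the given ones, one part $q$ of color $j$, and background parts. The rotation by $2\pi q/a_j$ about $w$ is $(g_1\cdots g_l)^{\pm1}$. If this rotation is trivial, the given entries are the non-integral entries of a marking as in Lemma 3.2. One may repeatedly increase the degree by $|\Gamma|$ and $q$ by $2a_j$.*

*Proof* Let $\gamma_i$ be the circular arc traced by $w_i$ under rotation about the $i$-th site through $2\pi(\alpha_i-\lfloor\alpha_i\rfloor)$. It ends at $w_{i-1}$. We first build a polygon, immersed in $\Sigma$ away from its corners, whose sides are the arcs $\gamma_i$ reversed.

Any two circular arcs with the same endpoints bound a lune, with prescribed orientation and angle in $(0,2\pi]$. This settles $l=2$. It also lets us replace any side by another arc with the same endpoints.

If there are at least three values, we triangulate the abstract polygon so that every triangle has three distinct values. To do so, take a fan from a corner whose value occurs only once, if there is one. Otherwise cut off a corner whose two neighbors have different values, and repeat. Map each triangle to the round disc through its three points with the correct orientation, and insert lunes along the diagonals and sides.

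Attach to the $i$-th side the sector between $\gamma_i$ and the $i$-th site, and identify the two radii of this sector by $g_i$. Slit glue $\lfloor\alpha_i\rfloor$ copies of $\Sigma$ along the radius. The result is a sphere in which all corners have become a single point.

The maps to $\Sigma$ descend to a branched cover of $\Sigma/\Gamma$ with the stated parts. Paths from the interior of the polygon to the apexes of the sectors have holonomies $g_i$. Slit gluing a further copy of $\Sigma$ along a side gives the last assertion. □

### 5.3 Cores

**Definition 5.4** A *core* is a cover, full for $s$, whose parts over $t_1,\dots,t_n$ are taken from $\Lambda$ and include all rare parts. It has exactly one further branch point, with profile $(q,1,\dots,1)$. We require that its degree $r$ satisfy $L\le r=O(L)$, and that $L=O(q)$.

**Proposition 5.5**

(a) *There is a core with $r\equiv d$ modulo $m$ and modulo every $b_j$. If $k>2$, we may also require $r\equiv d\pmod{2m}$.*

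(b) *If some $a_j\ge7$, there is a core of every degree $r\in[L,2L]$ with $r\equiv d$ modulo every $b_j$.*

*Proof* **The triangular case.** Take a marking that shows $\Lambda$ to be $a$-admissible, and delete its integral entries. If $2|\Gamma|+1$ entries are alike and not rare, bring $2|\Gamma|$ of them together by braid moves and delete them. One copy remains, so the rotations still generate $\Gamma$. (This reduction is familiar from the Conway–Parker theorem; see [7].) Repeating it leaves a marking of length $O(1)$ and formal degree $d$ which contains all rare parts.

Add a new color with signature entry $1$, and let $w$ be one of its sites. Its stabilizer is trivial and $|\Gamma|\ge4$, so Lemma 5.3 applies. The resulting cover is full, and by (2) its degree is congruent to $d$ modulo $|\Gamma|$. Increasing the degree gives a core of every degree in $[L,2L]$ congruent to $d$ modulo $|\Gamma|$. This proves (a).

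For (b) we have $a=(2,2,c)$. Put $x=r-d$. It suffices to shift the formal degree by $x$. In each of the three colors, append witnesses of total mass congruent to $x$ modulo $a_j$. Complete them formally to mass $x$ with a possibly negative number of background parts, whose spinors are $1$. Let $y$ be the total number of added parts. They contribute $x+x/c-y$ to $\sum(\alpha-1)$.

Let $X_j\in SU(2)$ lift the path of rotations from $0$ to $2\pi/a_j$ about a site of color $j$. A part $e$ has spinor conjugate to $-X_j^e$. The commutator subgroup of the binary dihedral group is $\langle X_3^2\rangle$. Modulo this subgroup, Lemma 3.2 for the identity map gives $X_1X_2X_3=-1$. So the new spinors have product $(-1)^{x+y}$ modulo $\langle X_3^2\rangle$.

Conjugating one old entry of color $1$ or $2$ by a power of $X_3$ changes the total product by an arbitrary element of $\langle X_3^2\rangle$. We can therefore obtain a marking in which $\nu$ has changed by $x+y$ modulo $2$. Its formal degree is $d+x$. It still generates $\Gamma$, because the rotation of the moved entry was a word in the other old rotations.

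**The cyclic case.** Fix any $r\in[L,2L]$ congruent to $d$ modulo $b_1$ and $b_2$. For $j=1,2$ we choose parts of color $j$ with mass $r$, as follows.

- If $a_j>1$, take all rare parts, one part from each residue class that occurs, at most $a_j$ further witnesses, and background parts.
- If $a_j=1$, take parts greater than $1$, together with between $1$ and $M$ ones.

The chosen parts have gcd $1$. Otherwise a prime $\ell\le2A$ would divide all parts of $\lambda_1$ and $\lambda_2$, contrary to $(\ell,\ell)$-admissibility. The number $N$ of chosen parts satisfies
$$N\le \frac r2+\frac r{\max(2,a_2)}+O(M).$$
If $a_2\ge2$, then also $N\ge r/(2a_2)$.

If $a_2\ge3$, then $N\le r$, and (F2) gives a core of degree $r$ with $q=N-1$. This proves both (a) and (b) in that case.

Let $a_2\le2$, so that $k\le2$. If $a_2=1$ and $N\le r$, add ones to both colors, increasing $r$, until $N=r+1$. If now $N\le r+1$, use (F2) again.

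Otherwise put $y=N-r-1=O(M)$. Choose parts greater than $1$ from a third heavy color until their ramification first reaches $y$. Decrease the last of them so that the ramification is exactly $y$, and complete with ones. By (F1) these three profiles belong to a polynomial of degree $r$. Its pole lies over the further branch point.

It remains to restore the decreased part. Along an arc from that point to the pole, slit glue a copy of the identity if $a_2=1$. If $a_2=2$, use a double cover, branched over $t_1,t_2$ when $a_1=2$, and over $t_2$ and the further branch point when $a_1=1$. Each copy increases the part by one, and adds only background parts over $t_1,\dots,t_n$. Fewer than $M$ copies are needed, and the degree is unchanged modulo $a_2$. □

### 5.4 Plugs

If $b_i>s_i$, parts divisible by $b_i$ cannot sum to $s_ip$. Plugs repair this.

**Lemma 5.6** *Suppose that $b$ is not spherical and $b_i>m$. There is a collection of at most $b_i$ covers of degree $O(M)$, branched only over $t_1,\dots,t_n$, with the following properties. Each has one distinguished part of color $i$, and its other parts are witnesses or background parts. The distinguished parts are multiples of $m$, their sum is $-m$ modulo $b_i$, and no nonempty subsum is divisible by $b_i$.*

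*Proof* The degree of any such cover is divisible by $b_{i'}$, and it is congruent to its distinguished part modulo $b_i$. So that part is a multiple of $m$. It suffices to find covers whose distinguished parts generate $m\mathbb Z/b_i\mathbb Z$, and then to take a shortest collection with sum $-m$.

In the cyclic case use the maps $x^e$ branched over $t_i$ and $t_{i'}$, where $e$ is a witness or a background part of color $i'$.

In the triangular case, $b_j=1$ for the third color $j$ with $a_j>1$. Consider the rotations of witnesses of colors $i'$ and $j$, at all sites. They generate a normal subgroup of $\Gamma$. By the presentation of the triangle group, this subgroup contains the rotation by $2\pi b_{i'}/a_i$ about a site $w$ of color $i$.

Write this rotation as $g_1\cdots g_l$, a product of at most $|\Gamma|$ witness rotations, and form the closed walk $w_0,\dots,w_l$ of Lemma 5.3. A stationary step can be removed at the cost of a factor which is a single witness rotation fixing $w$. A walk without stationary steps that takes only two values is a product of closed walks of length two. So our rotation is a product of elements of the stabilizer of $w$ of two kinds: single witness rotations, and products to which Lemma 5.3 applies.

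In the first kind, the site of the witness is antipodal to $w$, and $x\mapsto x^\alpha$ followed by the quotient by $\Gamma$ is a cover of the required form. The distinguished parts obtained from the two kinds generate a subgroup of $\mathbb Z/a_i$ that contains $b_{i'}$. Modulo $b_i$ it contains $m$. □

A *plug set* consists of these collections for whichever of $i,i'$ need them. It is empty if $b$ is spherical. Its total degree $\rho$ satisfies

$$m\mid\rho,\qquad b_j\mid mp+\rho\quad\text{for all $j$, whenever }p\equiv1\pmod k. \tag{7}$$

We can build four plug sets from disjoint parts, using witnesses from the same classes each time. Witnesses in one class agree modulo $2a_j$, so the total degrees $\rho_1,\dots,\rho_4$ agree modulo $2m$.

## 6 The main theorem

We need three further results.

- **(F4)** There is an absolute constant $c$ such that, for $0<\eta<1$ and $x\ge(2k/\eta)^c$, the interval $((1-\eta)x,x]$ contains a prime congruent to $1$ modulo $k$. This is Linnik's theorem in short intervals [8, 20].
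- **(F5)** Fix $k$ and $B\in\{3,4\}$. Every large $N\equiv B\pmod{\operatorname{lcm}(2,k)}$ is a sum of primes $p_1,\dots,p_B\equiv1\pmod k$ with $p_{i+1}\ge100p_i$ and $p_1\ge10^{-9}N$. This form of Vinogradov's theorem is a case of complexity one of [10].
- **(F6)** Suppose a primitive group of degree $d$ contains an element of prime order $p\ge2m+11$ with at most $m$ nontrivial cycles and more than $4m+8$ fixed points. Then it contains the alternating group (Jordan and Manning; see [22, Theorem 13.10]).

**Theorem 6.1** *There is an absolute constant $C$ with the following property. Let $\Lambda$ be a datum of degree $d$ with largest part $M$, each of whose partitions has at least $d/A$ parts, where $A\ge2$. If $\Delta(\Lambda)\ge A^CM$, then the following are equivalent:*

(a) *$\Lambda$ is $s$-admissible for every spherical signature $s$ with entries at most $2A$;*

(b) *$\Lambda$ is the datum of an indecomposable rational function;*

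(c) *$\Lambda$ is the datum of a rational function whose monodromy group is the alternating or symmetric group of degree $d$.*

*Proof* Clearly (c) implies (b), and (b) implies (a) by Lemma 3.2. Assume (a).

**Step 1: bounding $n$.** Call a partition light if its parts greater than $1$ have mass at most $d/4$. As long as there are two light partitions, merge them into one partition containing the parts greater than $1$ of both. A partition that is not light has ramification more than $d/8$, so we end with $n\le16$.

Merged partitions contain at least $d/2$ ones. Hence the bound $A$ still holds, and $\Delta$ decreases by a factor of at most $12$. Merged colors have background $1$, so the only admissibility conditions used in Sect. 5 are inherited from $\Lambda$. By splitting, (c) for the merged datum implies (c) for $\Lambda$. We may therefore use the constructions of Sect. 5.

**Step 2: choosing the primes.** We find a core of degree $r$, a number $B\le4$ of plug sets, and primes $p_i\equiv1\pmod k$, such that

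$$d=r+\sum_{i=1}^B(mp_i+\rho_i),\qquad d=O(p_i),\qquad r+\sum_{l<i}(mp_l+\rho_l)+\rho_i<p_i. \tag{8}$$

If some $a_j\ge7$, then $d=O(\Delta)$ by Lemma 5.1. Take $B=1$. In this case we replace the parameter $L$ of Sect. 5 by $\Delta/A^{C_0}$. Here $C_0$ is a fixed constant large enough for all the estimates there and below, and $C$ is much larger than $C_0$. By (F4) there is a prime $p_1\equiv1\pmod k$ with $r=d-\rho_1-mp_1\in[L,2L]$. By (7) and Proposition 5.5(b), there is a core of this degree.

Otherwise $m\le60$ and $k\le30$. Take the core of Proposition 5.5(a). For $B\in\{3,4\}$, the integer
$$N=(d-r-\rho_1-\dots-\rho_B)/m$$
is congruent to $B$ modulo $k$, by (7). We also need $N\equiv B\pmod2$. If $k=1$, there are no plugs and we choose $B$ accordingly. If $k=2$, this is automatic. If $k>2$, take $B=4$; then $N$ is even, since $r\equiv d$ and the $\rho_i$ agree modulo $2m$. Now (F5) gives (8).

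In both cases put $N=\sum p_i$.

**Step 3: forming the blocks.** Remove from $\Lambda$ the parts of the core and the undistinguished parts of the plugs. At least $d/(2A)$ parts of each color $j$ remain, all divisible by $b_j$.

We distribute them among cells $(i,z)$, where $1\le i\le B$ and $z$ is a site of $s$ of color $j$. The target mass of a cell is $s_jp_i$, plus the distinguished parts of color $j$ in the $i$-th plug set. A color with distinguished parts has only one site. The targets are multiples of $b_j$, and by (8) they add up to the available mass.

In each color, set aside $a_j$ witnesses from each class for each cell. Also set aside $KM$ background parts, where $K=O(1)$ is sufficiently large. Distribute the rest in proportion to the targets, with errors $O(M)$ in mass and $O(1)$ in number. This is possible because a vertex of the polytope of fractional distributions with prescribed masses and numbers splits only $O(1)$ parts.

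Every cell now falls short of its target. In all cells but one, correct the mass modulo $a_j$ with witnesses and fill up with background parts. The choice of $K$ leaves enough of them. Put everything that is left into the last cell. All targets are now met, and the numbers of parts are proportional to the targets up to $O(M)$.

Adjoin the negatives of the distinguished parts to their cells. We claim that the cells with index $i$ form a block for $p=p_i$.

Every subsum of a cluster is a multiple of $s_j$ lying between $-O(M)$ and $s_jp+O(M)$. If it is divisible by $p$, then it or its complement is zero. A zero subsum contains no negative member, by Lemma 5.6 and the divisibility of the positive members by $b_j$. Hence it is empty.

Proportionality gives $n_z\ge p/(4A)$. We also have $n_z\le p$: positive members are at least $s_j$, and at least $2s_j$ in a cluster with negative members.

Define $q_i$ by (3), so that $q_i-1=(n-2)mp_i-\sum_zn_z$. The core has $(n-2)r+q+1$ parts over $t_1,\dots,t_n$. A plug of degree $\rho$ has $(n-2)\rho+1$ undistinguished parts. Counting the parts of $\Lambda$ therefore gives

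$$\sum_{i=1}^B(q_i-1)=q-1. \tag{9}$$

By proportionality, $q_i=qp_i/N+O(M)$. Since $L=O(q)$ and $q=O(L)$, we get
$$2V^2<q_i<\frac{p_i}{2AV}.$$
Each $p-n_z$ is at most $p-p/(4A)$, and their sum is at least $2p$. So the third largest is at least $p/(2AV)$. This proves the claim.

**Step 4: gluing.** By (9), we can split the further branch point of the core into $B$ points with profiles $(q_i,1,\dots,1)$. Apply Theorem 4.4 to the blocks in increasing order. The degree condition holds by (8). Each output is indecomposable of degree greater than $m$, hence full, so it can serve as the next input.

The final cover has datum $\Lambda$. Its monodromy group is primitive and contains an element of order $p_B$. Since $d<(m+1)p_B$, this element has at most $m$ nontrivial cycles and at least $r$ fixed points. Now (F6) gives (c). □

**Corollary 6.2** *Under the hypothesis of Theorem 6.1, $H^0_d(\Lambda)\ne0$ if and only if either condition (a) holds, or $\Lambda$ is the datum of a composition $\mathbb P^1\to\Sigma/H\to\Sigma/G$ for a proper subgroup $H$ of a finite rotation group $G$. The hypothesis holds whenever $\Delta\ge M^{C+1}$. In particular, for fixed $M$ it holds outside finitely many families, each obtained by adding parts of one Euclidean signature to a fixed list of parts.*

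*Proof* If (a) fails for $s$, then by Lemma 3.2 no realization is full for $s$. This gives the first assertion. For the others take $A=M$, and ignore partitions consisting only of ones. □

*Example 6.3* Some lower bound on $\Delta$ is necessary. For a prime $d=4h+1$, the datum
$$\big((2^{2h},1),\ (4^h,1),\ (4^h,1)\big)$$
has $\Delta\le3$. It is realized by a Lattès map, which is indecomposable because its degree is prime. The monodromy group of every realization is a quotient of the $(2,4,4)$ triangle group, and is therefore solvable. So (b) holds and (c) fails.
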